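# The homotopy type of the space of metrics of positive isotropic curvature on a sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$, the space of metrics of positive isotropic curvature on $S^n$ is homotopy equivalent to its subspace of round metrics. Hence its observer moduli space is weakly contractible, and a smooth sphere bundle has a fibrewise metric of positive isotropic curvature only if it is linear.

## 1. Introduction

A metric in dimension $n\ge 4$ has *positive isotropic curvature* (PIC) if
$$I=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0$$
for every orthonormal four-frame. Closed PIC manifolds have been classified by Ricci flow [Ham, CZ, CTZ, Br, Hu1, BT]. We study the space of all PIC metrics. The best previous results on this question are the following.

- For positive scalar curvature in dimension three, Marques [Ma] proved that the moduli space is path-connected. Bamler and Kleiner [BK2] proved that the space of metrics is contractible or empty.
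- B.-L. Chen and X.-T. Huang [CH] proved that the moduli space of PIC metrics is path-connected for $S^4$ and certain other four-manifolds.
- Farrell, Gang, Knopf and Ontaneda [FGKO] proved that sphere bundles with fibrewise strictly $1/4$-pinched metrics are linear. This hypothesis is much stronger than PIC, and under it Ricci flow forms no necks.
- Haslhofer [Has] extended the Bamler–Kleiner stability theorem [BK1] to PIC flows. He proposed extending [BK2] as well, predicting that moduli spaces of PIC metrics are contractible.

As far as I know, even path-connectedness of the moduli space on $S^n$ was open for $n\ge5$. We determine the entire homotopy type of the space of metrics.

Spaces of metrics carry the $C^\infty$ topology. "Conformally flat" means locally conformally flat. Let
$$\mathcal R\subset\mathcal C\subset\mathcal P$$
be the spaces of metrics on $S^n$ that have constant curvature $1$, that are conformally flat and PIC, and that are PIC.

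**Theorem A.** *For $n\ge4$, the inclusion $\mathcal R\to\mathcal P$ is a homotopy equivalence. Thus*
$$\mathcal P\simeq \mathrm{Diff}(S^n)/O(n+1)\simeq \mathrm{Diff}_\partial(D^n).$$

Let $\mathrm{Diff}_{x_0}$ be the group of diffeomorphisms of $S^n$ that fix a point $x_0$ and act trivially on its tangent space.

**Corollary B.** *Let $n\ge4$.*

1. *The observer moduli space $\mathcal P/\mathrm{Diff}_{x_0}$ is weakly contractible. In particular, $\mathcal P/\mathrm{Diff}(S^n)$ is path-connected.*
2. *A smooth $S^n$-bundle over a CW complex has a fibrewise PIC metric if and only if it is the sphere bundle of a vector bundle. Every fibrewise PIC metric deforms, through such metrics, to a fibrewise round one.*
3. *For $n\ge5$, the path components of $\mathcal P$ correspond bijectively to the group $\Theta_{n+1}$ of homotopy spheres. For example, there are exactly $28$ on $S^6$. For $n=4$, the group $\pi_1(\mathcal P)$ is infinite.*

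The analogue of (1) for positive scalar curvature is false [BHSW]. I do not claim that the unmarked quotient $\mathcal P/\mathrm{Diff}(S^n)$ is contractible, and I treat only spheres. For $5\le n\le11$, the Ricci flow results quoted in §2 rely on the pinching estimate in the preprint [BT] of Brendle and Tsiamis.

**Method.** H. Huang [Hu1], extending an argument of Brendle [Br], controls the gluing map along a neck by capping the neck off. He then uses the uniqueness of tubular neighbourhoods of the centre of the cap, which is proved by dilating towards that centre.

Conformally, this dilation just lengthens the neck, so it is compatible with PIC. This gives a uniqueness theorem for caps in *families of PIC metrics* (Proposition 4). It follows that the first obstruction to Theorem A is additive under gluing along necks (§4). We then show that Ricci flow through singularities conserves this obstruction (§§5–6). The flow becomes extinct, so the obstruction vanishes.

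The use of families of singular flows, with conformally flat metrics as the target, comes from [BK2]. The conservation argument replaces the partial homotopies of that paper.

## 2. Results used

### Ricci flow

Write $R$ for scalar curvature and $\rho=((n-1)(n-2)/R)^{1/2}$. The cylinder $g_{\rm cyl}=g_{S^{n-1}}+dz^2$ has $\rho=1$.

A *model* is a pointed time slice $(Z,p)$ of the shrinking sphere, the shrinking cylinder, the Bryant soliton or Perelman's oval, scaled so that $\rho(p)=1$. Models are PIC and $O(n)$-symmetric, hence conformally flat. They form a compact set in the pointed smooth topology. As the base point of the Bryant soliton goes to infinity, the corresponding models converge to the cylinder. See [Br, CZ, BN, BDNS].

A Ricci flow spacetime is an $(n+1)$-manifold with a time function $t$, a vector field $\partial_t$ with $\partial_t t=1$, and metrics on the time slices satisfying $\mathcal L_{\partial_t}g=-2\,\mathrm{Ric}$. Slices may be noncompact, disconnected or empty.

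Let $g^s\in\mathcal P$ be a continuous family over a compact metric space $K$. Each $g^s$ is the initial slice of a unique *singular Ricci flow* $\mathcal M^s$. These spacetimes have the following properties.

**(R1)** Each $\mathcal M^s$ is oriented and has PIC slices. The sets $\{R\le\Lambda\}\subset\mathcal M^s$ are compact. Every compact connected domain in a slice embeds in $S^n$. There is $T$, independent of $s$, such that all slices with $t\ge T$ are empty.

**(R2)** For each $\varepsilon>0$ there is $\Lambda_\varepsilon$, independent of $s$, with the following property. If $R(x)\ge\Lambda_\varepsilon$, then the slice through $x$, based at $x$ and scaled by $\rho(x)^{-2}$, is $\varepsilon$-close to a model. Closeness is measured in $C^{\lfloor1/\varepsilon\rfloor}$ on the model ball of radius $1/\varepsilon$.

**(R3)** If $s_j\to s$, there are time-preserving embeddings $\phi_j$ into $\mathcal M^{s_j}$, defined on open sets exhausting $\mathcal M^s$ and equal to the identity at $t=0$. The pullbacks of $g$ and $\partial_t$ converge smoothly on compact sets to those of $\mathcal M^s$. For each $\Lambda$ and all large $j$, we have $\phi_j(\{R\le\Lambda+1\})\supset\{R\le\Lambda\}$.

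Existence, uniqueness and (R3) are [Has, Theorem 1.1, Corollary 1.2 and the paragraph after it, Theorem 1.3]. The flows are limits, as in [KL], of the flows with surgery of [Ham, CZ] for $n=4$ and of [Br] for $n\geq 12$. The restriction $n\ge12$ enters only through the pinching estimate, which [BT] proves for all $n\ge5$.

A sphere contains no nontrivial incompressible space form. So in these constructions all necks have cross-section $S^{n-1}$, and all components of slices are spheres. This gives the topological assertions in (R1) and excludes quotient models. The list of models in (R2) is the classification in [BN, BDNS].

The constants in the surgery construction depend on the initial metric only through an upper curvature bound and positive lower bounds for the isotropic curvature and the volume of unit balls (compare [Hu2, §3]). These bounds determine the pinching, lifetime and noncollapsing estimates. The constants are therefore uniform over $K$.

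We also use the following case of the classification [Ham, CZ, Br, BT].

**(S)** A closed simply connected PIC manifold is diffeomorphic to $S^n$.

### Conformal geometry

Cartan's normal conformal connection develops paths in a conformal manifold into $S^n$. Development solves an ODE, so it depends smoothly on the path and continuously on the conformal class. To fix the initial condition, use the representative metric with a fixed volume form and orthonormalize a fixed basis at the base point.

Where the class is flat, development is invariant under homotopy of paths and gives conformal local diffeomorphisms. By Liouville's theorem these are unique up to Möbius transformations. By Kuiper's theorem [Ku], a closed simply connected conformally flat manifold develops diffeomorphically onto $S^n$.

## 3. Uniqueness of caps in families

For a closed manifold $N$, let $\mathcal P(N)$ be its space of PIC metrics and $\mathcal C(N)$ the subspace of conformally flat ones. Write $g_E$ for the Euclidean metric.

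**Lemma 1.** *For any metric $g$, the set of functions $u>0$ for which $u^{-2}g$ is PIC is convex. The inclusion $\mathcal R\to\mathcal C$ is a weak homotopy equivalence.*

*Proof.* For a four-frame spanning $V$, the conformal change formula gives
$$u^{-1}I(u^{-2}g)=u\,I(g)+2\operatorname{tr}_V\nabla^2u-4|du|^2/u.\tag{1}$$
The right side is concave in $u$, which proves convexity.

Represent each conformal class by its metric with a fixed volume form. A function $u$ that is admissible for one class is admissible for nearby classes. A partition of unity therefore gives a section of the projection from $\mathcal P(N)$ to its set of conformal classes. By convexity,

(†) this projection is a homotopy equivalence.

The same argument applies to $\mathcal C(N)$. It also applies when the metric is prescribed on some closed discs: choose the volume form accordingly and require $u=1$ there.

By Kuiper's theorem and continuity of development, $\mathcal R$ is a bundle over the flat conformal classes on $S^n$. Its fibre is $\text{Möb}(n)/O(n+1)$, which is contractible. The second claim now follows from (†). ∎

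The next lemma is a conformal form of the neck construction in [MW, Hoe].

**Lemma 2.** *Let $e^{2w}g_E$ be PIC near $0\in\mathbb R^n$, and let $\rho_0>0$. One can change the metric conformally in an arbitrarily small punctured ball, keeping PIC, so that it equals the cylinder $\rho_0^2|x|^{-2}g_E$ near $0$.*

*Proof.* By (1), PIC means that
$$L_V(w)=-\operatorname{tr}_V\nabla^2w+|dw|_V^2-2|dw|^2>0$$
for all four-planes $V$. Put $r=|x|$. Choose $r_0$ small, so that $L_V(w)\ge\mu>0$ and $|dw|\le A$ for $r\le r_0$, and $12Ar_0\le1$.

Let $f(r)$ vanish for $r\ge r_0$ and satisfy $f'=-\alpha/r$, where $0\le\alpha\le1$ and $\dot\alpha:=-r\alpha'\ge0$. With $\theta=|dr|_V^2\in[0,1]$, a computation gives
$$r^2L_V(f)=(2-\theta)\alpha(2-\alpha)-\theta\dot\alpha\ge\alpha-\dot\alpha .$$
The cross terms in $L_V(w+f)$ are at least $-6A\alpha/r$. Hence
$$L_V(w+f)\ge\mu+r^{-2}(\alpha/2-\dot\alpha).$$
Choose $\alpha$ with $\dot\alpha\le\alpha/2+\mu r^2/2$, equal to $0$ for $r\ge r_0$ and to $1$ for small $r$. This is possible: the second term lets $\alpha$ leave $0$, and the first lets it grow exponentially in $z=-\log r$.

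Near $0$ the metric is now $e^{2v}g_{\rm cyl}$, where $v$ converges smoothly to a constant as $z\to\infty$. Such a metric is PIC whenever $|dv|+|\nabla^2v|$ is small. Far along the cylinder, interpolate slowly between $v$ and $\log\rho_0$. ∎

Apply Lemma 2 to a round metric, then invert and dilate. This gives an $O(n)$-invariant, conformally Euclidean PIC metric $g_D$ on the closed unit ball $D$, equal to $|x|^{-2}g_E$ near $\partial D$. We call $(D,\rho_0^2g_D)$ the *cap of radius $\rho_0$*.

**Lemma 3.** *Let $W$ be compact and simply connected, with spherical boundary components and a collar $\partial W\times[0,w]$. Let $c_0$ be a flat conformal class on $W$. To each class $c$ near $c_0$ that is flat on the collar, one can continuously assign a flat class $r(c)$ that equals $c$ on $\partial W\times[0,w/2]$. If $c$ is flat, then $r(c)=c$.*

*Proof.* Cover $W$ by the components of $\partial W\times[0,w)$ and finitely many coordinate balls disjoint from $\partial W\times[0,w/2]$. Call these sets $O_a$. Take a subordinate partition of unity $\chi_a$, and fix a path from a base point to each $O_a$.

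Define $F_{c,a}:O_a\to S^n$ by developing along the fixed path and then continuing inside $O_a$. In a ball, continue along a straight segment. In a collar, use any path; the choice does not matter, because the collar is simply connected and $c$ is flat there. Using $S^n\subset\mathbb R^{n+1}$, put
$$F_c=\frac{\sum\chi_aF_{c,a}}{|\sum\chi_aF_{c,a}|}.$$
If $c$ is flat, all the $F_{c,a}$ are restrictions of one developing map. Hence $F_c$ is defined and is an immersion for $c$ near $c_0$. Set $r(c)=F_c^*[g_{S^n}]$. ∎

Now fix finitely many disjoint embeddings $e_i:D\to N$ and radii $\rho_i$. Let $\mathcal P(N,e)\subset\mathcal P(N)$ and $\mathcal C(N,e)\subset\mathcal C(N)$ be defined by the conditions $e_i^*g=\rho_i^2g_D$.

**Proposition 4.** *The inclusions $\mathcal P(N,e)\to\mathcal P(N)$ and $\mathcal C(N,e)\to\mathcal C(N)$ are weak homotopy equivalences.*

The first assertion is of the same type as the Chernysh–Walsh theorem and its extension by Kordaß [Ko]. We need both assertions.

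*Proof.* Extend the $e_i$ to disjoint charts. We describe the construction in one chart and perform it in all of them simultaneously.

By (†), we may replace the two spaces by their sets of conformal classes $X\subset Y$. Let $\sigma\mapsto c_\sigma$ be a map $(D^k,\partial D^k)\to(Y,X)$, with $k\ge0$. We must deform it, as a map of pairs, into $X$. Let $\chi$ be a cutoff function equal to $1$ near $0$.

*Step 1: normalize the 1-jet.* Let $\gamma_\sigma\in c_\sigma$ have determinant $1$ in the chart. Pull back by the flow, up to time $1$, of the vector field $-\frac12\chi(x)(\log\gamma_\sigma(0))x$. Then do the same with $-\frac12\chi(x)\Gamma_\sigma(x,x)$, where $\Gamma_\sigma$ denotes the Christoffel symbols at $0$ of the new $\gamma_\sigma$. Now $\gamma_\sigma=g_E+O(|x|^2)$. Both fields vanish for $\sigma\in\partial D^k$.

*Step 2: make all classes Euclidean on a small ball.* In the conformally flat case, $c_\sigma$ has a unique conformal chart $f_\sigma(x)=x+O(|x|^3)$ near $0$. It is continuous in $\sigma$ and is the identity for $\sigma\in\partial D^k$. For small $\varepsilon$, push $c_\sigma$ forward by the isotopy
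$$x\mapsto x+\tau\chi(x/\varepsilon)(f_\sigma(x)-x),\qquad0\le\tau\le1.$$

In the PIC case, choose continuous PIC representatives $g_\sigma$, and write $g_\sigma=e^{2w_\sigma}\gamma_\sigma$ in the chart. For $A$ large, all the metrics $g'_\sigma=e^{2w_\sigma-A|x|^2}g_E$ are PIC at $0$. Also $g'_\sigma-g_\sigma=O(|x|^2)$.

As in [BH], take a logarithmic cutoff $\eta$, supported in $\{|x|<\varepsilon\}$ and equal to $1$ near $0$, with $|x||\nabla\eta|+|x|^2|\nabla^2\eta|\le\varepsilon$. On its support, the 2-jets of
$$g_\sigma+\tau\eta\,(g'_\sigma-g_\sigma)$$
are within $O(\varepsilon)$ of convex combinations of the 2-jets of $g_\sigma$ and $g_\sigma'$ at $0$. For a fixed 1-jet, curvature is affine in the second derivatives. So these metrics are PIC for small $\varepsilon$. For $\sigma\in\partial D^k$, their conformal class does not change.

*Step 3: dilate.* Let $\Phi_\lambda$, $0<\lambda\le1$, be an isotopy of $N$ with $\Phi_1=\mathrm{id}$ and $\Phi_\lambda(x)=\lambda x$ on each disc. Call a class $c$ *$\lambda$-good* if $\Phi_\lambda^*c\in X$. This means that $c$ has a PIC representative equal to the transplanted cap on each $\lambda D$.

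A $\lambda$-good class is $\lambda'$-good for every $\lambda'<\lambda$. Indeed, put the cap on $\lambda'D$ and the cylinder $\rho_i^2|x|^{-2}g_E$ on $\{\lambda'\le|x|\le\lambda\}$.

By Step 2 and Lemma 2, each $c_\sigma$ is $\lambda$-good for some small $\lambda$. So are nearby members of the family, as one sees by taking representatives with the same volume form. By compactness, one $\lambda_0$ works for all $\sigma$. The classes over $\partial D^k$ are $\lambda$-good for every $\lambda\le1$. Thus $\Phi_\lambda^*c_\sigma$, with $\lambda$ going from $1$ to $\lambda_0$, is the required homotopy. ∎

## 4. An additive obstruction

A *piece* is a compact, oriented, simply connected PIC manifold $W$ with parametrized collars $S^{n-1}\times[0,1]$ at its boundary components. We require the metric to agree to infinite order, along each boundary component, with a constant multiple of $g_{\rm cyl}$. The boundary may be empty.

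Attaching caps gives a closed manifold $\widehat W$, which is a sphere by (S). Put $\mathcal P(W)=\mathcal P(\widehat W,e)$ and $\mathcal C(W)=\mathcal C(\widehat W,e)$. We view these as spaces of metrics on $W$ with fixed boundary jets.

A *family of pieces* over a cube $F$ is a continuous map $F\to\mathcal P(W)$, taken up to continuous families of diffeomorphisms that preserve the orientation and the collars. A *flattening* of a piece is a path in $\mathcal P(W)$ from its metric into $\mathcal C(W)$. When pieces are glued along boundary spheres, their flattenings glue by taking unions. This operation is strictly associative.

By Proposition 4, the pair $(\mathcal P(W),\mathcal C(W))$ has the same connectivity as $(\mathcal P,\mathcal C)$. This gives:

**(E)** If $(\mathcal P,\mathcal C)$ is $(k-1)$-connected and $\dim F\le k-1$, then every continuous flattening of a family over $\partial F$ extends over $F$.

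Let $G=\mathrm{Diff}^+(S^n)$, and form the homotopy quotients
$$\mathbf P=\mathcal P\times_GEG,\qquad\mathbf C=\mathcal C\times_GEG.$$
By Lemma 1, $\mathbf C$ is weakly equivalent to $BSO(n+1)$. So it is connected and simply connected. Define
$$A_0=\pi_0(\mathbf P),\qquad A_k=H_k(\mathbf P,\mathbf C;\mathbb Z)\quad(k\ge1).$$
Write $0\in A_0$ for the component containing $\mathbf C$.

Consider a family $W$ over an oriented $k$-cube $F$, with a flattening over $\partial F$. Cap it off and choose an orientation-preserving identification $\widehat W\cong S^n$. We obtain a map
$$\big(F\times\{0\}\cup\partial F\times[0,1],\ \partial F\times\{1\}\big)\to(\mathcal P,\mathcal C),\tag{2}$$
and hence an element $o(W)\in A_k$. Other trivializations differ by a map from a disc to $G$, which is homotopic to a constant. So $o(W)$ is well defined. It is zero if the flattening extends over $F$.

**Proposition 5.**

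*(a) The set $A_0$ is a commutative monoid with identity $0$. For every $k\ge0$, if two families and their boundary flattenings are glued along one boundary sphere, then*
$$o(W_1\cup W_2)=o(W_1)+o(W_2).$$

*(b) Suppose that $(\mathcal P,\mathcal C)$ is $(k-1)$-connected; for $k=0$ this is no condition. Then a map $f:(D^k,\partial D^k)\to(\mathcal P,\mathcal C)$ with $o(f)=0$ deforms, as a map of pairs, into $\mathcal C$.*

*Proof.* We first show:

(∗) A conformally flat piece $W$ with one boundary component can be deformed in $\mathcal C(W)$ to a piece isometric to a cap.

By the theorems of Kuiper and Liouville, we may identify $\widehat W$ conformally with $\mathbb R^n\cup\{\infty\}$ so that the attached cap is $D$ with its standard coordinates. Then $W=\{|x|\ge1\}\cup\{\infty\}$. Its metric is conformal to the inverted cap metric, and the two agree to infinite order along $|x|=1$. Lemma 1 joins them, proving (∗).

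In proving additivity we may cap all the other boundary components first. So assume that $W_1$ and $W_2$ each have just one.

*Part (a), $k=0$.* By Proposition 4, each element of $A_0$ is represented by some $\widehat W$, where $W$ has any prescribed number of boundary components of radius $1$. Define
$$[\widehat W_1]+[\widehat W_2]=[W_1\cup W_2],$$
gluing by an orientation-reversing isometry of the boundaries.

Suppose $[\widehat W_1]=[\widehat W_1']$, and let $a$ be any orientation-preserving isometry between their caps. Some orientation-preserving diffeomorphism $\widehat W_1\to\widehat W_1'$ pulls the second metric back into the path component of the first. By the disc theorem, we may isotope it so that it extends $a$. By Proposition 4, the two metrics are then joined in $\mathcal P(W_1)$. So the sum depends neither on the representatives nor on the gluing isometry. Other radii reduce to radius $1$ by scaling.

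Commutativity is clear. For associativity, represent the middle summand by a piece with two boundary components. By (∗), $0$ is an identity.

*Part (a), $k\ge1$.* As in (2), the families give maps $f_i:(D^k,\partial D^k)\to(\mathcal P(W_i),\mathcal C(W_i))$. Precompose with self-maps of $(D^k,\partial D^k)$ homotopic to the identity. We can arrange that $f_1$ is a constant $c_1\in\mathcal C(W_1)$ on the right half-disc, and that $f_2$ is a constant $c_2\in\mathcal C(W_2)$ on the left half-disc.

The class of $f_1\cup f_2$ is then the sum of the classes of $f_1\cup c_2$ and $c_1\cup f_2$. By (∗), these are $o(W_1)$ and $o(W_2)$.

*Part (b).* The map $\mathcal P\times EG\to\mathbf P$ is a fibration, and $\mathcal C\times EG$ is the preimage of $\mathbf C$. So it suffices to deform the image of $f$ into $\mathbf C$. For $k=0$ this is the definition of $o(f)=0$. For $k\ge2$ it follows from the relative Hurewicz theorem.

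For $k=1$, homotopy classes of paths with both ends in $\mathbf C$ form the group $\pi_1(\mathbf P)$, and $A_1$ is its abelianization. By Proposition 4, any two elements are represented by paths $f_i$ in $\mathcal P(W_i)$ with ends in $\mathcal C(W_i)$, where $W_i$ has one boundary component of radius $1$. By (∗), the boundary of the square $(a,b)\mapsto f_1(a)\cup f_2(b)$ represents their commutator. Thus $\pi_1(\mathbf P)$ is abelian and equals $A_1$. ∎

## 5. Cutting a family of flows into pieces

Fix $k\ge0$ and $K=[0,1]^k$. Let $g^s\in\mathcal P$, $s\in K$, be a continuous family that is round for $s\in\partial K$. Put $B=K\times[0,T]$. For $b=(s,t)$, let $(M_b,g_b)$ be the time-$t$ slice of $\mathcal M^s$. Over $\partial K\times[0,T]$, the slices are round or empty.

### 5.1 Local trivializations

**Lemma 6** (compare [BK2, §4])**.** *For each $b_0\in B$ and each compact domain $X\subset M_{b_0}$, there are orientation-preserving embeddings $\iota_b:X\to M_b$, for $b$ near $b_0$, with $\iota_{b_0}$ the inclusion. They have the following properties.*

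1. *The metrics $\iota_b^*g_b$ are continuous in $b$ in the smooth topology. So are the transition maps between any two such families, and the transition maps to the given identification $M_{(s,0)}=S^n$.*
2. *If $\operatorname{int}X$ contains $\{R\le\Lambda\}\cap M_{b_0}$, then $\iota_b(\operatorname{int}X)$ contains $\{R\le\Lambda\}\cap M_b$ for $b$ near $b_0$.*

*Proof.* Each $\mathcal M^s$ is connected. Otherwise, by (R1), $R$ would attain a minimum on a component missing $t=0$. This contradicts $\partial_tR=\Delta R+2|\mathrm{Ric}|^2$.

Fix a frame at a point of the initial sphere. Consider finite lists of instructions of two kinds:

- follow for unit time the geodesic of the current slice whose initial velocity has given components in the frame, and parallel transport the frame;
- flow along $\partial_t$ for a given positive or negative time, and push the frame forward.

Write $b_0=(s_0,t_0)$. By connectedness, every point of $\mathcal M^{s_0}$ is reached by such a list. Carry out the same list in $\mathcal M^s$, followed by a short variable geodesic and a short variable time flow. By (R3) and continuous dependence for ODEs, this defines a chart $\psi_s$ for $s$ near $s_0$. Moreover, $\phi_j^{-1}\psi_{s_j}\to\psi_s$ smoothly whenever $s_j\to s$.

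Cover a compact spacetime neighbourhood of $X$ by finitely many such charts $\psi^a_{s_0}$, with a partition of unity $\chi_a$. Let $J_s(x)$ be the Riemannian centre of mass, in the time slice, of the points $\psi^a_s(\psi^a_{s_0})^{-1}(x)$ with weights $\chi_a(x)$. For $s$ near $s_0$ this is a time-preserving embedding. Again $\phi_j^{-1}J_{s_j}\to J_s$ smoothly whenever $s_j\to s$.

Let $\iota_{(s,t)}$ be the flow of $\partial_t$ for time $t-t_0$, followed by $J_s$. The convergence just stated gives (1).

For (2), let $b_j\to b_0$ and $x_j\in M_{b_j}$ with $R(x_j)\le\Lambda$. By (R3) and (R1), a subsequence of $\phi_j^{-1}(x_j)$ converges to a point of $M_{b_0}$ with $R\le\Lambda$. This point lies in $\operatorname{int}X$. So $x_j\in\iota_{b_j}(\operatorname{int}X)$ for large $j$ in the subsequence, which proves (2). ∎

### 5.2 Necks

Put $m=3^{k+1}$ and $L=200m$. Fix $\delta>0$ so small that metrics $O(\delta)$-close to $g_{\rm cyl}$ in $C^2$ have the following properties. They are uniformly PIC. Their lengths and their function $\rho$ are within one percent of those of $g_{\rm cyl}$. Their lowest Ricci eigenspace is a line making an angle less than $1/100$ with the axis.

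Call a model $(Z,p)$ *cylindrical* if $p$ lies on the middle sphere of an $O(n)$-invariant annulus
$$\big(S^{n-1}\times[-L,L],\ e^{2f(z)}g_{\rm cyl}\big),\qquad\|f\|_{C^2}\le\delta.$$
These functions $f$ are bounded in every $C^l$. Indeed, $f''$ is a smooth function of $R$, $f$ and $f'$, and all derivatives of $R$ are bounded because the set of models is compact.

All models in some open neighbourhood $\mathcal O$ of the cylinder are cylindrical. To see this, write a nearby model as $dr^2+\varphi^2g_{S^{n-1}}$. Its lowest Ricci eigenline is radial by symmetry. So $K_1=-\varphi''/\varphi$ is near $0$, and $K_2=(1-\varphi'^2)/\varphi^2$ is near $1$ in $C^1$. The identity $K_2'=2(\varphi'/\varphi)(K_1-K_2)$ then shows that $\varphi$ is near $1$ in $C^2$.

For each point $x$ of large curvature, fix an approximation by a model as in (R2), with error tending uniformly to $0$ as $R(x)\to\infty$. Call $x$ a *neck point* if its model is cylindrical. Its *neck* is the parametrized image of the annulus. For sequences with $R(x_j)\to\infty$, we have:

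**(N1)** If the $x_j$ are neck points, the rescaled metrics in their neck charts subconverge smoothly to a metric conformal to $g_{\rm cyl}$.

**(N2)** If the rescaled pointed slices converge to a model in $\mathcal O$, then $x_j$ is a neck point for large $j$.

### 5.3 The cuts

The remaining construction depends on a large number $\Lambda$. The notation $o(1)$ refers to $\Lambda\to\infty$ and is uniform in all other choices.

Cover $B$ by finitely many trivializations from Lemma 6 whose images contain $\{R\le\Lambda^7\}$. Subdivide $B$ into a fine grid of cubes $Q$, with centres $b_Q$. Let $Q^+$ be the concentric cube of $3/2$ times the size, intersected with $B$. Each $Q^+$ meets at most $m$ such enlarged cubes.

Take the grid so fine that each $Q^+$ lies in one trivialization, which we use to transport objects from $M_{b_Q}$ to $M_b$ for $b\in Q^+$. By uniform continuity we may also require the following.

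**(U)** On $\{R\le\Lambda^6\}$, the transported metrics over $Q^+$, and the transition maps over $Q^+\cap Q'^+$, vary with $b$ by less than $e^{-\Lambda}$ in $C^{\lfloor\Lambda\rfloor}$.

In each $M_{b_Q}$, select a maximal collection of disjoint necks whose neck points satisfy $\Lambda\le R\le\Lambda^5$. It is finite, because these necks lie in a compact set and have volume bounded below. In each selected neck we choose a *slab* $S^{n-1}\times[a-3,a+3]$, with $|a|\le L/2$, and transport it over $Q^+$.

*The slabs can be chosen so that, for each $b$, all slabs in $M_b$ are disjoint.* Treat the cubes in order. Consider a neck of radius $\rho$ and one earlier neighbouring cube. Slabs of that cube that meet the neck have nearly the same radius. They are more than $L\rho/3$ apart, since they lie near the middles of disjoint necks. Our neck is a union of ten sets of diameter less than $L\rho/4$, so at most ten such slabs occur.

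By (U), each of these slabs sweeps out a set of diameter less than $8\rho$ as $b$ varies. It therefore excludes an interval of values of $a$ of length less than $15$. Since $150m<L$, some value of $a$ remains.

Translate the coordinate on each slab to $z\in[-3,3]$. Let $\eta(z)$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $\chi_Q(b)$ be a cutoff equal to $1$ on $Q$ and supported in $Q^+$. On each slab of $Q$, replace $g_b$ by
$$\tilde g_b=g_b+\chi_Q(b)\,\eta(z)\,(\rho^2g_{\rm cyl}-g_b),\tag{3}$$
where $\rho$ is the value at the neck point. Elsewhere put $\tilde g_b=g_b$. This is a continuous family of PIC metrics. The symbols $R$ and $\rho$ continue to refer to $g_b$.

For large $\Lambda$ there are no slabs over $K\times\{0\}$. There are none over $\partial K\times[0,T]$, because a round sphere has no almost cylindrical region.

Let $\Sigma_Q$ be the union of the spheres $\{z=0\}$ in the slabs of $Q$.

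**Lemma 7.** *There is $C_0$ such that the following holds for all large $\Lambda$. Let $W$ be the closure of a component of $M_{b_Q}\setminus\Sigma_Q$ containing a point $x$ with $\Lambda^2\le R(x)\le\Lambda^4$. Then $W$ is compact, lies within distance $C_0\rho(x)$ of $x$, and satisfies $C_0^{-1}R(x)\le R\le C_0R(x)$.*

*Proof.* Otherwise take counterexamples $(W_j,x_j)$ with both $\Lambda$ and the proposed constant tending to infinity. By (R2), the rescaled pointed slices subconverge to a model $(Z,p)$. It suffices to show that $W_j$ stays in the image of a fixed compact subset of $Z$. This is clear if $Z$ is compact.

Otherwise $Z$ is a cylinder or a Bryant soliton. In each end choose a point $y$ far from $p$, so that the model based at $y$ lies in $\mathcal O$. We may assume that the ball of radius $10L\rho(y)$ about $y$ lies in an almost cylindrical annulus not containing $p$.

By (N2), the corresponding points $y_j$ are neck points for large $j$. Their scalar curvatures lie in $[\Lambda_j,\Lambda_j^5]$. By maximality, the neck of $y_j$ meets a selected neck. So a sphere of $\Sigma_Q$ lies in the image of the annulus.

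This sphere is almost orthogonal to the lowest Ricci eigenline. Its projection to the factor $S^{n-1}$ of the annulus is therefore a covering, hence a diffeomorphism. Thus it separates $p$ from that end. Doing this in each end confines $W_j$ to a fixed compact set. ∎

Call the closure of a component of $M_{b_Q}\setminus\Sigma_Q$ *retained* if it meets $\{R\le\Lambda^3\}$. It either lies in that set or contains a point with $R=\Lambda^3$. So by Lemma 7 it is compact and lies in $\{R\le C_0\Lambda^3\}$.

There are finitely many retained components. By (R1), the cutting spheres separate, and each retained component is a domain in $S^n$ bounded by spheres. It is simply connected by van Kampen's theorem. After transport, and with the metrics $\tilde g_b$, it is a family of pieces over $Q$.

Now let $F$ be a face of the grid, of any dimension. For $b\in F$, cut $M_b$ along $\bigcup_{Q\supset F}\Sigma_Q$. The *retained pieces over $F$* are the resulting components that lie in a retained piece of some cube $Q\supset F$. The slabs are disjoint and move continuously. By the parametrized isotopy extension theorem, these components are families of pieces over $F$.

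Call a retained piece over $F$ *thin* if $R\ge2\Lambda^2$ on it for all $b\in F$. For large $\Lambda$ we have:

**(P1)** Over a face of $F$, a retained piece over $F$ is a union of retained pieces, glued in the pattern of a tree. If it is thin, so are they.

**(P2)** If $F\subset Q$, every retained piece over $F$ either lies in a retained piece over $Q$ or is thin.

Property (P1) follows from the definitions. Property (P2) holds because, by (U), the retained pieces over $Q$ cover $\{R\le\Lambda^3/2\}$ for every $b\in Q$.

### 5.4 Flattening the thin pieces

A choice of metrics or flattenings on retained pieces is *compatible* if the choice over each face $F$ restricts, over every face of $F$, to the union of the choices there.

**Lemma 8.** *For large $\Lambda$, the thin pieces over all faces have compatible flattenings. Over $\partial K\times[0,T]$ these can be taken constant.*

*Proof.* We begin with a compactness observation. Take $\Lambda_j\to\infty$ and thin pieces $W^j$ over faces $F_j$. Each lies in a retained piece of a cube, to which Lemma 7 applies. Rescale at a point of $W^j$ and pass to a subsequence. By (R2) and (U), the slices converge to a model $(Z,g_Z)$, uniformly in $b\in F_j$. The pieces stay in a fixed compact set.

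Only boundedly many slabs meet that set. Indeed, they come from at most $m$ cubes, and those of one cube are disjoint and have rescaled volume bounded below. By (N1) and (U), their parametrizations subconverge smoothly to *conformal* embeddings into $Z$.

Hence the $W^j_b$ converge to a compact collared domain $W\subset Z$. We can choose collar-preserving trivializations $W\to W_b^j$ converging to the inclusion, uniformly in $b$. In the limit, (3) is a conformal change. So in these trivializations,
$$[\tilde g_b]\longrightarrow[g_Z]\quad\text{smoothly, uniformly in }b\in F_j.\tag{4}$$
Moreover, the rescaled metrics $\tilde g_b$ stay in a precompact set of uniformly PIC metrics.

By induction on $d=\dim F$, we now construct compatible conformally flat metrics $h_b$ on the thin pieces over $F$ such that:

- $h_b=\tilde g_b$ on the collars of width $2^{-d-1}$;
- $h_b-\tilde g_b=o(1)$ in each scale-invariant $C^l$ norm.

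Over faces in $\partial K\times[0,T]$, take $h_b=g_b$. For any other face, (P1) and the inductive hypothesis define $h_b$ over $\partial F$. It equals $\tilde g_b$ on collars of width $2^{-d}$.

Suppose that extensions over the $d$-faces with error $o(1)$ do not exist. Then there are $l$, $\varepsilon>0$ and a sequence $(\Lambda_j,F_j,W^j)$ for which no extension has $C^l$ error less than $\varepsilon$. Pass to a subsequence and trivialize as above.

Extend $h_b-\tilde g_b$ from $\partial F_j$ to $F_j$ by coning to zero at the centre; for $d=0$ use zero. This gives metrics $h'_b=\tilde g_b+o(1)$ that are cylindrical on the collars of width $2^{-d}$. By (4), Lemma 3 applies to $[h'_b]$ for large $j$, with $c_0=[g_Z]$.

Let $h_b$ be the metric in $r([h_b'])$ with the same volume form as $h_b'$. It is conformally flat. It has the prescribed values over $\partial F_j$ and on the collars of width $2^{-d-1}$. By (4) and continuity of $r$, we have $h_b-\tilde g_b\to0$ smoothly. This contradiction completes the induction, which has only $k+2$ steps.

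The rescaled metrics $\tilde g_b$ on thin pieces are uniformly PIC. So for large $\Lambda$ the straight paths from $\tilde g_b$ to $h_b$ are PIC. They are the required flattenings. ∎

## 6. Conservation of the obstruction

*Proof of Theorem A.* We show by induction on $k\ge0$ that $(\mathcal P,\mathcal C)$ is $k$-connected. Assume that it is $(k-1)$-connected, and let $f:(K,\partial K)\to(\mathcal P,\mathcal C)$ be a map, where $K=[0,1]^k$. By Lemma 1, we may assume $f(\partial K)\subset\mathcal R$. By Proposition 5(b), it suffices to prove that $o(f)=0$.

Apply §5 to $f$, with $\Lambda$ large. Give the thin pieces the flattenings of Lemma 8. Give all pieces over faces in $\partial K\times[0,T]$ the constant flattening.

Now flatten the remaining retained pieces over faces $F$ of dimension at most $k-1$, in order of increasing dimension. By (P1), the earlier choices glue to a flattening over $\partial F$. By (E), this extends over $F$.

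Every retained piece over a $k$-face $F$ now has a flattening over $\partial F$. For oriented $F$, define
$$c(F)=\sum_{W\text{ retained over }F}o(W)\in A_k.$$
Thin pieces contribute zero, since their flattenings extend over $F$. If $F$ is a facet of a cube $Q$, then (P1), (P2) and Proposition 5(a) give
$$c(F)=\sum_{W\text{ retained over }Q}o(W|_F).\tag{5}$$

Suppose $k=0$. A family of pieces over an interval $Q$ has the same class in $A_0$ at both endpoints. By (5), $c$ takes the same value at all vertices of $[0,T]$. At $0$ this value is $o(f)$. At $T$ it is the empty sum. Hence $o(f)=0$.

Suppose $k\ge1$. Let $W$ be retained over $Q$, and give the facets of $Q$ the boundary orientation. Add the relative cycles (2) over these facets. By compatibility, the contributions of the flattenings cancel in pairs. What remains is the boundary of the chain $Q\to\mathcal P(\widehat W)$. Therefore (5) gives
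$$\sum_{F\subset\partial Q}c(F)=0.$$
Sum over all cubes $Q$. The interior faces cancel, so
$$\sum_{F\subset\partial B}c(F)=0.$$

Faces in $K\times\{T\}$ contribute zero, because the slices there are empty. Faces in $\partial K\times[0,T]$ contribute zero, because their cycles lie in $\mathcal C$.

Over $K\times\{0\}$, the only piece is $S^n$ with the family $f$. The flattenings over interior $(k-1)$-faces of $K$ cancel in pairs, and those over $\partial K$ are constant. So these faces contribute $\pm o(f)$. Hence $o(f)=0$, and the induction is complete.

Together with Lemma 1, this shows that $\mathcal R\to\mathcal P$ is a weak homotopy equivalence. Both spaces are metrizable Fréchet manifolds, so it is a homotopy equivalence [Pa].

Finally, $\mathcal R=\mathrm{Diff}(S^n)/O(n+1)$. Two round metrics that agree at $x_0$ differ by a unique element of $\mathrm{Diff}_{x_0}$. Thus $\mathcal R$ is a principal $\mathrm{Diff}_{x_0}$-bundle over the contractible space of inner products on $T_{x_0}S^n$. The standard equivalence $\mathrm{Diff}_{x_0}\simeq\mathrm{Diff}_\partial(D^n)$ completes the proof. ∎

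*Proof of Corollary B.* (1) The group $\mathrm{Diff}_{x_0}$ acts freely on metrics. By the slice theorem [Eb], $\mathcal P\to\mathcal P/\mathrm{Diff}_{x_0}$ is a principal bundle. We have just shown that the inclusion of the fibre through a round metric is a homotopy equivalence. So the base is weakly contractible.

(2) Fibrewise PIC metrics and fibrewise round metrics are sections of the associated bundles with fibres $\mathcal P$ and $\mathcal R$. By Theorem A, every section of the first deforms into the second, cell by cell. A section of the second is a reduction of the structure group to $O(n+1)$.

(3) For $n\ge5$, we have $\pi_0\mathrm{Diff}_\partial(D^n)\cong\Theta_{n+1}$ by the theorems of Smale and Cerf [Ce]. Watanabe [Wa] proved that $\pi_1\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\ne0$. ∎

## References

- [BDNS] S. Brendle, P. Daskalopoulos, K. Naff, N. Sesum, *Uniqueness of compact ancient solutions to the higher-dimensional Ricci flow*, J. reine angew. Math. 795 (2023).
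- [BH] C. Bär, B. Hanke, *Local flexibility for open partial differential relations*, Comm. Pure Appl. Math. 75 (2022).
- [BHSW] B. Botvinnik, B. Hanke, T. Schick, M. Walsh, *Homotopy groups of the moduli space of metrics of positive scalar curvature*, Geom. Topol. 14 (2010).
- [BK1] R. Bamler, B. Kleiner, *Uniqueness and stability of Ricci flow through singularities*, Acta Math. 228 (2022).
- [BK2] R. Bamler, B. Kleiner, *Ricci flow and contractibility of spaces of metrics*, arXiv:1909.08710.
- [BN] S. Brendle, K. Naff, *Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions*, Geom. Topol. 27 (2023).
- [Br] S. Brendle, *Ricci flow with surgery on manifolds with positive isotropic curvature*, Ann. of Math. 190 (2019).
- [BT] S. Brendle, R. Tsiamis, *Ricci flow on manifolds with positive isotropic curvature in all dimensions*, arXiv:2610.02325. For earlier cases see Z. Chen, arXiv:2410.21078 ($n\ge9$), and J. H. Cho, arXiv:2608.26598 ($n=8$).
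- [Ce] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970).
- [CH] B.-L. Chen, X.-T. Huang, *Path-connectedness of the moduli spaces of metrics with positive isotropic curvature on four-manifolds*, arXiv:1401.0405.
- [CTZ] B.-L. Chen, S.-H. Tang, X.-P. Zhu, *Complete classification of compact four-manifolds with positive isotropic curvature*, J. Differential Geom. 91 (2012).
- [CZ] B.-L. Chen, X.-P. Zhu, *Ricci flow with surgery on four-manifolds with positive isotropic curvature*, J. Differential Geom. 74 (2006).
- [Eb] D. Ebin, *The manifold of Riemannian metrics*, Proc. Sympos. Pure Math. 15 (1970).
- [FGKO] T. Farrell, Z. Gang, D. Knopf, P. Ontaneda, *Sphere bundles with 1/4-pinched fiberwise metrics*, arXiv:1505.03773.
- [Ham] R. Hamilton, *Four-manifolds with positive isotropic curvature*, Comm. Anal. Geom. 5 (1997).
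- [Has] R. Haslhofer, *Uniqueness and stability of singular Ricci flows in higher dimensions*, Proc. Amer. Math. Soc. 150 (2022); arXiv:2110.03412.
- [Hoe] S. Hoelzel, *Surgery stable curvature conditions*, Math. Ann. 365 (2016).
- [Hu1] H. Huang, *Classification of compact manifolds with positive isotropic curvature*, arXiv:2305.18154.
- [Hu2] H. Huang, *Open manifolds with uniformly positive isotropic curvature*, arXiv:2311.15825.
- [KL] B. Kleiner, J. Lott, *Singular Ricci flows I*, Acta Math. 219 (2017).
- [Ko] J.-B. Kordaß, *On the space of Riemannian metrics satisfying surgery stable curvature conditions*, arXiv:1808.00581.
- [Ku] N. Kuiper, *On conformally-flat spaces in the large*, Ann. of Math. 50 (1949).
- [Ma] F. C. Marques, *Deforming three-manifolds with positive scalar curvature*, Ann. of Math. 176 (2012).
- [MW] M. Micallef, M. Wang, *Metrics with nonnegative isotropic curvature*, Duke Math. J. 72 (1993).
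- [Pa] R. Palais, *Homotopy theory of infinite dimensional manifolds*, Topology 5 (1966).
- [Wa] T. Watanabe, *Some exotic nontrivial elements of the rational homotopy groups of* $\mathrm{Diff}(S^4)$, arXiv:1812.02448.
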